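\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\setlist[enumerate,1]{label=(\alph*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cus}{Cus}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\tG}{\tilde G}
\newcommand{\Gad}{G_{\mathrm{ad}}}

\begin{document}

\title[Ordinary basic sets of finite reductive groups]{On ordinary basic sets of finite reductive groups in non-defining characteristic}
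\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group defined over $\F_q$ with Frobenius endomorphism $F$, and let $\ell\nmid q$ be a prime. We prove that every $\ell$-block of $G^F$, and of each central quotient of $G^F$, has an ordinary basic set. Both $\ell$ and the defining characteristic may be bad, and the centre of $G$ may be disconnected.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be an $\ell$-block of a finite group. An \textbf{ordinary basic set} for $B$ is a subset of $\Irr(B)$ whose restrictions to the $\ell$-regular elements form a $\Z$-basis of $\Z\IBr(B)$. Such a set gives the number $l(B)$ of irreducible Brauer characters, and it reduces the decomposition matrix to a square submatrix. Our goal is to prove the following long-standing conjecture for finite reductive groups in non-defining characteristic, where its study goes back to Geck and Hiss \cite{GHi}.

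\begin{conjecture}
Every block of a finite group has an ordinary basic set.
\end{conjecture}

Let $G$ be a connected reductive group defined over $\F_q$, of characteristic $p$, with Frobenius endomorphism $F$. Let $\ell\neq p$ be a prime. Hollenbach \cite[Theorems 1.1 and 1.2]{Hol} considered simple, simply connected groups of exceptional type and good primes $\ell$. He showed that each quasi-isolated $\ell$-block of $G^F$ has an $e$-Harish-Chandra series as an ordinary basic set. At bad primes the characters in these series need not stay linearly independent modulo $\ell$. We show that basic sets nevertheless exist, with no hypothesis on the group, the block or the prime.

\begin{thm}\label{A}
Let $G$ be any connected reductive group defined over $\F_q$ and let $\ell\nmid q$. Then every $\ell$-block of $G^F$ has an ordinary basic set. These sets can be chosen so that their union is stable under diagonal automorphisms and consists of characters trivial on $Z(G^F)_\ell$.
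\end{thm}

Existence was known when $\ell$ is good and prime to $|(Z(G)/Z^\circ(G))_F|$, by \cite{GHi,Ge93}. It was also known for classical groups with connected centre and $\ell=2$ \cite{Ge94}, for the unipotent $2$-blocks of some further classical groups \cite{Cha}, and for $\mathrm{SL}_n(q)$ and $\mathrm{SU}_n(q)$ \cite{KT,Den}. For exceptional groups at bad primes, the closest result is due to Roth \cite{Roth}, who builds on Brunat--Dudas--Taylor \cite{BDT}. It covers the unipotent blocks of adjoint groups in good characteristic, and we use it.

The main cases that we have to add are the spin groups at $\ell=2$, the simply connected groups $E_6$ and $E_7$ at $\ell=3$ and $\ell=2$ respectively, the non-unipotent quasi-isolated blocks at bad primes, and bad defining characteristic. For most quasi-isolated blocks the familiar basic set survives.

\begin{thm}\label{B}
Let $G$ be simple, simply connected of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, and let $s\in G^{*F}$ be a semisimple $\ell'$-element. Suppose that $\ell$ is good for $C^\circ_{G^*}(s)$ and does not divide $|Z(G^F)|$. Then $\Irr(B)\cap\E(G^F,s)$ is an ordinary basic set for every block $B$ in $\E_\ell(G^F,s)$.
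\end{thm}

Generating sets at bad primes were studied in \cite{HolT}. The point of Theorem \ref{B} is linear independence. The last assertion of Theorem \ref{A} lets us pass to central quotients, and so to simple groups.

\begin{cor}\label{C}
Let $G$ and $\ell$ be as in Theorem \ref{A}, and let $Z\leq Z(G^F)$. Then every $\ell$-block of $G^F/Z$ has an ordinary basic set.
\end{cor}

Section 2 reduces Theorem \ref{A} to quasi-isolated blocks of simple, simply connected groups. Section 3 treats type $A$ and the blocks that can be reached with generalized Gelfand--Graev characters. Section 4 determines the linear relations among reductions of characters of exceptional groups and completes the proof. For $E_6$ and $E_7$ in small characteristic it uses a recent theorem of Eteve \cite{Ete}. We do not claim that our basic sets are always unitriangular. Suzuki and Ree groups are not considered.

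\section{Universal basic sets}

We identify a union of blocks $U$ with its set of ordinary irreducible characters, and ``basic set'' always means ordinary basic set. We write $f^\circ$ for the restriction of a class function to the $\ell$-regular elements, and put
\[\Lambda(U)=\Z\IBr(U)=\sum_{\chi\in U}\Z\chi^\circ.\]
A subset of $U$ is \textbf{generating} if its reductions span $\Lambda(U)$. Let $\langle\ ,\ \rangle^\circ$ be the usual scalar product with the sum restricted to $\ell$-regular elements. It takes values in $\Z[1/\ell]$ on $\Lambda(U)$, and distinct blocks are orthogonal for it.

We use the following facts freely (see \cite{CE,DM,GM}). For a semisimple $\ell'$-element $s\in G^{*F}$, the union $\E_\ell(G^F,s)$ of the series $\E(G^F,st)$, with $t\in C_{G^*}(s)^F$ an $\ell$-element, is a union of blocks. Each $z\in Z(G^*)^F$ defines a linear character $\hat z$ of $G^F$. Lusztig induction preserves series. Lusztig induction and restriction commute with multiplication by the characteristic function of the $\ell$-regular elements.

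If $L^*$ is an $F$-stable Levi subgroup containing $C^\circ_{G^*}(x)C_{G^*}(x)^F$, then $\pm R_L^G$ is a bijection $\E(L^F,x)\to\E(G^F,x)$. If $C_{G^*}(s)\leq L^*$, the resulting bijection $\E_\ell(L^F,s)\to\E_\ell(G^F,s)$ comes from a Morita equivalence \cite{BR}.

We need the Mackey formula also for $q=2$. The idea of obtaining it by base change appears in work of Cotner \cite{Cot}. We include a short argument and claim no novelty for it.

\begin{lem}\label{Mackey}
The Mackey formula for Lusztig induction holds in $G$.
\end{lem}

\begin{proof}
Let $P$ be parabolic with unipotent radical $V$ and $F$-stable Levi complement $L$. Let $\tau_P^G(g,l)\in\Z$ be the Lefschetz number of $y\mapsto gyl^{-1}$ on $\{y\in G\mid y^{-1}F(y)\in V\}$. The Mackey formula for $L\leq P$ and $M\leq Q$ says that, for $l\in L^F$ and $m\in M^F$,
\[|L^F||M^F|\sum_{g\in G^F}\tau^G_P(g,l)\tau^G_Q(g,m)
=|G^F|\sum_{x,h}\tau^L_{L\cap{}^xQ}(l,h)\,\tau^{{}^xM}_{P\cap{}^xM}({}^xm,h).\]
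Here $x\in G^F$ is such that $L\cap{}^xM$ contains a maximal torus, and $h\in(L\cap{}^xM)^F$.

Let $r\nmid p|G^F|$ be a prime and $\sigma$ the cyclic shift of $G^r$. By \cite{BM}, the formula can only fail in the presence of a Frobenius-stable simple component of type $E$. So it holds for $(G^r,F\sigma)$, $P^r$ and $Q^r$. Take $l$ and $m$ diagonal. Modulo $r$, only $\sigma$-fixed points contribute to the sums and group orders. At these points the Lefschetz numbers are congruent to those for $G$, by the fixed point formula \cite[Theorem 3.2]{DL}. Hence the identity for $G$ holds modulo infinitely many primes.
\end{proof}

A class function is \textbf{absolutely cuspidal} if all its proper Lusztig restrictions vanish. For such functions $f$ on $L^F$ and $f'$ on $L'^F$, the Mackey formula gives
\begin{equation}\label{scal}
\langle R_L^Gf,R_{L'}^Gf'\rangle=\sum_{g\in L^F\backslash G^F,\ {}^gL'=L}\langle f,{}^gf'\rangle,
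\end{equation}
and the same holds for $\langle\ ,\ \rangle^\circ$.

\emph{From now on $G$ is semisimple and simply connected.} Fix a regular embedding $G\subseteq\tG$, so that $\Gad^F=\tG^F/Z(\tG^F)$. Let $G^\vee$ be the dual of $\Gad$, and put $\Omega=Z(G^\vee)$. Then $|\Omega^F|=|Z(G^F)|$.

For an ordinary or Brauer irreducible character $\chi$ of $\tG^F$, let $\kappa(\chi)$ be the length of its restriction to $G^F$. By \cite{Lu88}, the restriction of an ordinary character is multiplicity free. Thus irreducible characters of $G^F$ extend to their stabilisers in $\tG^F$. For $\chi\in\E(\Gad^F,t)$, the number $\kappa(\chi)$ is the number of $z\in\Omega^F$ with $\hat z\chi=\chi$. This equality holds if and only if an element of $G^{\vee F}$ conjugating $t$ to $zt$ fixes the Jordan correspondent of $\chi$. Finally, an automorphism of a simple algebraic group commuting with $F$ fixes all unipotent characters in each family that it stabilises \cite[\S4.5]{GM}.

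\begin{definition}\label{univ}
Let $U$ be a union of sets $\E_\ell(G^F,s)$. A basic set $X$ of $U$ is \textbf{universal} if it has the following properties.
\begin{enumerate}[label=(U\arabic*)]
\item $X$ is $\tG^F$-stable and its members are trivial on $Z(G^F)_\ell$.
\item If $\chi_I$ extends some $\chi\in U$ to its stabiliser $I$ in $\tG^F$, then $\chi_I^\circ$ is an integral combination of the $\psi^\circ$ with $\psi\in\Irr(I\mid X)$.
\end{enumerate}
Here $\Irr(I\mid X)$ is the set of characters lying over members of $X$.
\end{definition}

\begin{prop}\label{Clifford}
Let $X$ be a basic set of $U$ satisfying \textup{(U1)}.
\begin{enumerate}
\item $X$ is universal if and only if $\Irr(K^F\mid X)$ is a generating subset of $\Irr(K^F\mid U)$ for every connected reductive $K$ over $\F_q$ with $[K,K]=G$. In particular the notion does not depend on $\tG$.
\item Let $X$ be universal with $U=\Irr(G^F)$. Let $K$ be connected reductive, with simply connected covering $\pi\colon G\to[K,K]$. Then $K^F$ has a basic set $Y$ as in Theorem \ref{A}. Every member of $\Irr(K^F\mid X)$ differs from a member of $Y$ by a linear character of $K^F/\pi(G^F)$ of $\ell$-power order.
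\end{enumerate}
\end{prop}

\begin{proof}
Put $N=G^F$. We begin with two observations.

(i) \emph{If $X$ is universal, $T$ is a finite abelian group and $N\leq H\leq\tG^F\times T$, then $\Irr(H\mid X)$ is generating.} Indeed, by Gallagher's theorem, a character of $H$ over $\chi\in U$ is induced from the restriction to $H_\chi$ of some $\chi_I\times\mu$ with $\mu\in\Irr(T)$. Apply the same restriction and induction to the relation in (U2).

(ii) \emph{Let $H/N$ be abelian and $Z\leq Z(H)$ with $Z\cap N=1$. If $\Irr(H\mid X)$ is generating, so is $\Irr(H/Z\mid X)$.} In a relation for a character of $H/Z$, we may discard the terms that are non-trivial on $Z_{\ell'}$. The other terms become trivial on $Z_\ell$ after twisting by linear characters of $H/N$ of $\ell$-power order.

Let $K$ be as in (b), with regular embedding $K\subseteq\tilde K$. Let $H\leq\tilde H$ be the fibre products of $K^F\leq\tilde K^F$ with $\tG^F$ over $\Gad^F$. Embed $N$ by $g\mapsto(\pi(g),g)$. Commutators in $\tilde H$ can be computed from lifts to $G$, so $\tilde H/N$ is abelian. Hence $\tilde H$ embeds in $\tG^F\times\tilde H/N$. Also $K^F=H/(1\times Z(\tG^F))$. So (i) and (ii) give the direct implication in (a).

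For the converse, let $NZ(\tG^F)\leq I\leq\tG^F$ and put
\[Z_0=\{g^{-1}F(g)\mid g\in G\cap IZ(\tG)\}\leq Z(G).\]
Let $K$ be the central product of $G$ and the torus $Z(\tG)$ over $Z_0$. By Lang's theorem, $K^F\to\tG^F$ has image $I$. Its kernel is central and meets $N$ trivially. So (ii) gives (U2).

We now prove (b). Restriction from $\tilde H$ to $N$ is multiplicity free. By (U1), we can choose above each $\tilde H$-orbit in $X$ a character $\tilde\chi\in\Irr(\tilde H)$ trivial on $Z(\tilde K^F)_\ell\times Z(\tG^F)_\ell$. Let $Y'$ consist of the constituents of all $(\tilde\chi\mu)|_H$ with $\mu\in\Irr(\tilde H/N)_{\ell'}$. This set is $\tilde H$-stable. The members of $Y'$ above $\chi\in X$ have Clifford correspondents $\chi_0\mu$, where $\chi_0$ is a fixed extension to $H_\chi$ and $\mu$ runs through $\Irr(H_\chi/N)_{\ell'}$. So $Y'$ represents $\Irr(H\mid X)$ up to twists of $\ell$-power order, and it is generating by (i).

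Let $c\in H/N$ have order prime to $\ell$. Consider the space of $N$-invariant functions on the $\ell$-regular elements of the coset $c$. Its dimension is $|\IBr(N)^c|$. This equals $|X^c|$, since $X$ is a stable basic set. By (i) for $\langle N,c\rangle$, the space is spanned by the restrictions of the $\chi_0$ with $\chi\in X^c$. These are therefore linearly independent.

Now suppose $\sum_{\psi\in Y'}a_\psi\psi^\circ=0$. Restricting to $c$ gives $\sum_\mu a_{\Ind(\chi_0\mu)}\,\mu(c)=0$ for every $\chi\in X$ and every $c\in(H_\chi/N)_{\ell'}$. Hence all $a_\psi$ vanish, and $Y'$ is a basic set of $H$. Take for $Y$ its members that factor through $K^F$.
\end{proof}

\begin{lem}\label{reduce}
Suppose that all simply connected semisimple groups of dimension less than $\dim G$ have universal basic sets. If $G$ is not simple, or if $s$ is not quasi-isolated, then $\E_\ell(G^F,s)$ has a universal basic set.
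\end{lem}

\begin{proof}
Definition \ref{univ} only involves the finite groups $G^F\leq\tG^F$. It is preserved by direct products and by restriction of scalars. This deals with the first case.

In the second case, $C_{G^*}(s)$ lies in a proper $F$-stable Levi subgroup $L^*$, and $[L,L]$ is simply connected. Let $Y$ be the basic set of $L^F$ given by Proposition \ref{Clifford}(b). Then $X=\pm R_L^G(Y\cap\E_\ell(L^F,s))$ is a basic set satisfying (U1).

Let $[K,K]=G$ and $L_K=LZ(K)$. By both parts of Proposition \ref{Clifford}, the set $\Irr(L_K^F\mid Y)$ is generating. For each $\ell'$-lift $s_K\in K^{*F}$ of $s$, the bijection $\pm R_{L_K}^K\colon\E_\ell(L_K^F,s_K)\to\E_\ell(K^F,s_K)$ is compatible with reduction modulo $\ell$ and with restriction to $L^F$ and $G^F$. So $\Irr(K^F\mid X)$ is generating, and Proposition \ref{Clifford}(a) applies.
\end{proof}

Suppose that the irreducible Brauer characters have been assigned integers, called \textbf{levels}. We call $\varphi$ the \textbf{leading term} of an ordinary character $\chi$ if $\chi^\circ-\varphi$ is a sum of irreducible Brauer characters of smaller level than $\varphi$. The next criterion follows ideas in \cite{KT,Den}.

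\begin{lem}\label{criterion}
Let $\tilde s\in\tG^{*F}$ be an $\ell'$-lift of $s$, and put $\tilde U=\E_\ell(\tG^F,\tilde s)$. Suppose that each $\varphi\in\IBr(\tilde U)$ has multiplicity free restriction to $G^F$ and a level depending only on that restriction. Suppose also that each $\varphi$ is the leading term of some $\chi\in\tilde U$ that is trivial on $Z(G^F)_\ell$ and has $\kappa(\chi)\geq\kappa(\varphi)$. Then $U=\E_\ell(G^F,s)$ has a universal basic set.
\end{lem}

\begin{proof}
Choose one $\varphi$ for each restriction that occurs, and a corresponding $\chi$. Let $X$ consist of the constituents of these $\chi|_{G^F}$. The $\kappa(\chi)$ conjugate constituents of $\chi|_{G^F}$ share equally the $\kappa(\varphi)$ Brauer constituents of top level. So each has exactly one. This gives an equivariant unitriangular bijection $X\to\IBr(U)$, $\psi\mapsto\varphi_\psi$.

Let $G^F\leq I\leq\tG^F$. An extension of $\psi$ to $I_\psi$ has an extension of $\varphi_\psi$ as its leading term, and twisting produces all extensions of $\varphi_\psi$. Inducing to $I$, we see that every irreducible Brauer character over $U$ is the leading term of a member of $\Irr(I\mid X)$. This proves (U2).
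\end{proof}

\begin{lem}\label{indexl}
Let $N\lhd H$ have index $\ell$. Let $\tilde U$ be a union of blocks of $H$, and $U$ the union of the blocks that it covers. Call an irreducible ordinary or Brauer character of $H$ \emph{split} if its restriction to $N$ is reducible.
\begin{enumerate}
\item The split members of $\IBr(\tilde U)$ and the reductions of the split members of $\tilde U$ span the same subspace of $\Lambda(\tilde U)/\ell\Lambda(\tilde U)$.
\item Let $\tilde X$ be a basic set of $\tilde U$ with as many split members as $\IBr(\tilde U)$. Let $X$ be the set of constituents of its restrictions. Then the reductions of $X$ are independent and span a sublattice of $\Lambda(U)$ of finite index prime to $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
An invariant character induces to $0$ in $\Lambda(\tilde U)/\ell\Lambda(\tilde U)$. So both subspaces in (a) equal the image of $\Lambda(U)$ under induction.

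In (b), the map $\F_\ell X\to\F_\ell\IBr(U)$ is an $H/N$-map between spaces of equal dimension. On fixed points it is the isomorphism $\F_\ell\tilde X\to\F_\ell\IBr(\tilde U)$. As $H/N$ is an $\ell$-group, its kernel is zero.
\end{proof}

The last lemma of this section is a variant of the argument in \cite{GHi,Ge93}.

\begin{lem}\label{gen}
Let $G$ be simple. Suppose that $\ell$ is good for $C^\circ_{G^*}(s)$ and $\ell\nmid|Z(G^F)|$. Let $[K,K]=G$, and let $s_K\in K^{*F}$ be an $\ell'$-lift of $s$. Then $\E(K^F,s_K)$ is a generating subset of $\E_\ell(K^F,s_K)$. In particular, if $\E(G^F,s)$ is a basic set, then it is universal.
\end{lem}

\begin{proof}
Let $t_K\in C_{K^*}(s_K)^F$ be an $\ell$-element with image $t\in G^*$. Then $M=C^\circ_{G^*}(st)$ is a Levi subgroup of $C=C^\circ_{G^*}(s)$ with $t\in Z(M)$. As $G^*$ is adjoint, $|Z(C)/Z^\circ(C)|$ is the greatest common divisor of the marks of the nodes deleted from the affine diagram. This divides the order of $s$. Hence $t\in Z^\circ(M)$.

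The group $C_{G^*}(st)^F/M^F$ embeds in $\Omega^F$, so it is an $\ell'$-group. Taking the norm shows that $t$ lies in the identity component $S$ of its fixed points on $Z^\circ(M)$. Let $L^*\leq K^*$ be the preimage of $C_{G^*}(S)$. Every $\chi\in\E(K^F,s_Kt_K)$ then equals $\pm R_L^K(\hat t_K\lambda)$ with $\lambda\in\E(L^F,s_K)$. So $\chi^\circ=\pm R_L^K(\lambda)^\circ$.
\end{proof}

\section{Unitriangular basic sets}

In this section $G$ is simple and simply connected.

\subsection{Basic sets in type $A$}

We adapt the basic sets of \cite{KT,Den} so that their central characters have order prime to $\ell$.

\begin{prop}\label{typeA}
Let $G^F=\mathrm{SL}_n(\epsilon q)$ with $\epsilon=\pm1$ and $\ell\mid q-\epsilon$. Then $G^F$ has a universal basic set.
\end{prop}

\begin{proof}
The characters $\chi_\mu$ of $\tG^F=\mathrm{GL}_n(\epsilon q)$ are labelled by partition-valued functions $\mu$ on $\bar\F_q^\times$ of total size $n$ with $\mu(\alpha^{\epsilon q})=\mu(\alpha)$. We let one-part partitions label Steinberg characters. Linear characters act by translating $\alpha$.

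The irreducible Brauer characters $\varphi_\mu$ are labelled by the $\mu$ supported on $\ell'$-elements. Moreover $\chi_\mu^\circ$ is $\varphi_\mu$ plus terms that are smaller in the dominance order \cite{DJ,Ge91,BR}. As the level of $\varphi_\mu$, take the sum of the dimensions of the unipotent classes with Jordan types $\mu(\alpha)$.

Let $m$ be the largest power of $\ell$ dividing $q-\epsilon$ and all parts of all $\mu(\alpha)$. Then $\kappa(\varphi_\mu)=m\,\kappa(\chi_\mu)$ by \cite{KT,Den}. Define $\nu(\alpha\beta)=\mu(\alpha)/m$ for $\alpha$ an $\ell'$-element and $\beta$ a root of $X^m+(-1)^m$, and let $\nu$ be empty elsewhere.

These roots have product $1$, so $\chi_\nu$ is trivial on $Z(\tG^F)_\ell$. The function $\nu$ is fixed by the $m$-th roots of unity and by the stabiliser of $\mu$. So $\kappa(\chi_\nu)\geq\kappa(\varphi_\mu)$.

Finally, $\chi_\nu^\circ$ is expressed in terms of the $\chi_{\mu'}^\circ$ by Lusztig induction of unipotent characters. The coefficient of $\chi^\circ_{\mu'}$ is, up to sign, the trace of a permutation of the tensor factors on a Littlewood--Richardson multiplicity space. That space is zero unless $\mu$ dominates $\mu'$, and it is one-dimensional for $\mu'=\mu$. Since $\chi_\nu$ is a character, its leading term is $\varphi_\mu$. Apply Lemma \ref{criterion}.
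\end{proof}

\subsection{Generalized Gelfand--Graev characters}

For the rest of this section, $G$ is not of type $A$ and $p$ is good. Put $\tilde U=\E_\ell(\Gad^F,1)$. For unipotent $u\in G^F$, let $A(u)$ and $A_G(u)$ be the component groups of its centralisers in $\Gad$ and $G$. Let $Z_G(u)$ be the image of $Z(G)$ in $A_G(u)$. The $\Gad^F$-class of $u$ splits into $m(u)\leq|Z_G(u)^F|$ classes of $G^F$.

The generalized Gelfand--Graev character $\Gamma_u$ of $\Gad^F$ is induced from a $p$-subgroup, so it is projective. It is induced from the corresponding character of the image of $G^F$, which is stable under $C_{\Gad^F}(u)$. Frobenius reciprocity gives the following, for $\chi$ an ordinary or Brauer irreducible character.
\begin{enumerate}[label=(W\arabic*),start=0]
\item If $\langle\Gamma_u,\chi\rangle=1$, then $\chi|_{G^F}$ is multiplicity free and its constituents are stable under $C_{\Gad^F}(u)$. In particular $\kappa(\chi)\leq m(u)$.
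\end{enumerate}

A \textbf{pair} $(t,E)$ consists of a semisimple element $t\in G^\vee$ and a special character $E$ of the Weyl group $W(t)$ of its centraliser. Let $f_E$ be the order of the group attached to the family of $E$. The truncated induction $j(E)\in\Irr(W)$ is the Springer character of a unipotent class $\OO(t,E)$ with trivial local system.

If the class of the pair is $F$-stable, we take $t$ rational. We then write $\E(t,E)\subseteq\E(\Gad^F,t)$ for the set of Alvis--Curtis duals of the characters in the family of $E$. The \textbf{level} of its members is $\dim\OO(t,E)$. We use the following results.
\begin{enumerate}[label=(W\arabic*)]
\item \cite{Lu92,GM00,Ta16} Let $\chi\in\E(t,E)$ and $\OO=\OO(t,E)$. Then $\langle\Gamma_v,\chi\rangle=0$ unless $v\in\overline\OO$. If $A(u)$ is abelian for $u\in\OO$, then $\sum_u\langle\Gamma_u,\chi\rangle=|A(u)|/n_\chi$. The sum is over the $\Gad^F$-classes in $\OO^F$, and $n_\chi$ is the denominator of the degree polynomial.
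\item (H\'ezard, Lusztig; see \cite[\S2]{GHe}) We have $f_E\leq|A(u)|$ for $u\in\OO(t,E)$. Call the pair \emph{maximal} if equality holds. Every $F$-stable unipotent class comes from an $F$-stable maximal pair with $t$ isolated. For a maximal pair with $t$ isolated, all constituents of $\Ind_{W(t)}^WE-j(E)$ are Springer characters of classes of smaller dimension than $\OO(t,E)$.
\item \cite[Proposition 3.2]{Ta13} Every $F$-stable unipotent class comes from a maximal pair whose image in $G^*$ is quasi-isolated and $F$-stable, and whose class is stable under a subgroup $\Omega'\leq\Omega^F$ of order $|Z_G(u)^F|$.
\end{enumerate}

Let $u\in\OO(t,E)^F$. We say that $\chi\in\E(t,E)$ is \textbf{attached} to $u$ if it occurs once in $\Gamma_u$, and does not occur in the $\Gamma_v$ for the other rational classes in $\OO(t,E)$. For isolated $t$, the next lemma is due to Geck and H\'ezard \cite[\S4]{GHe}; see also \cite[\S5]{Ta13}.

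\begin{lem}\label{attached}
Let $(t,E)$ be an $F$-stable maximal pair with $A(u)$ abelian. Then every member of $\E(t,E)$ is attached to some $u\in\OO(t,E)^F$, and every such $u$ occurs.
\end{lem}

\begin{proof}
The map $F$ stabilises each factor of $C_{G^\vee}(t)$ that is not of type $A$. In exceptional types and in type $D_4$ there is at most one such factor. In the other classical types they act on the eigenspaces of $t$ for $1$ and $-1$. Hence $n_\chi=f_E$ on $\E(t,E)$, and (W1) gives the first claim.

The last assertion of (W2) holds for all maximal pairs. To see this, choose an isolated $t'$ with $W(t)$ parabolic in $W(t')$, and let $E'$ be the truncated induction of $E$ to $W(t')$. Comparing lowest terms of generic degrees gives
\[f_E^{-1}=\sum_{a(E'')=a(E)}\langle\Ind E,E''\rangle f_{E''}^{-1},\]
where $f_{E''}^{-1}$ is the lowest coefficient of the generic degree. As $f_{E'}\leq|A(u)|=f_E$, the pair $(t',E')$ is maximal and all other constituents $E''$ have $a(E'')>a(E)$. The constituents of $\Ind^WE''$ belong to classes whose Springer fibres have dimension at least $a(E'')$, by \cite[\S10]{Lu92}. The assertion follows.

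Let $\Theta\in\mathbb C\E(t,E)$ be the Alvis--Curtis dual of the almost character of $(t,E)$. On unipotent elements, $\Theta$ is the dual of the almost character of $\Ind_{W(t)}^WE$. Lusztig's formula for $\Gamma_u$ (\cite[\S7]{Lu92}, \cite[\S13]{Ta16}) shows that $j(E)$ contributes $\pm1$ to $\langle\Gamma_u,\Theta\rangle$, and that Springer characters of classes of smaller dimension contribute $0$. So $\Gamma_u$ has a constituent in $\E(t,E)$.
\end{proof}

\begin{lem}\label{triples}
Suppose given at least $|\IBr(\tilde U)|$ triples $(u_i,\Psi_i,\chi_i)$ with the following properties. The character $\Psi_i$ is projective and its constituents occur in $\Gamma_{u_i}$. We have $\chi_i\in\tilde U\cap\E(t_i,E_i)$ and $u_i\in\OO(t_i,E_i)$. Finally, $\langle\Psi_i,\chi_j\rangle=\delta_{ij}$ whenever $u_i$ and $u_j$ are geometrically conjugate. Then $\IBr(\tilde U)=\{\varphi_i\}$, where $\varphi_i$ is the constituent of $\chi_i^\circ$ that pairs non-trivially with $\Psi_i$. If we give $\varphi_i$ the level of $\chi_i$, then:
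\begin{enumerate}[label=\textup{(T)}]
\item No $\chi\in\tilde U$ has a Brauer constituent of level larger than its own. Each $\varphi\in\IBr(\tilde U)$ is the leading term of some $\chi\in\tilde U$ of the same level.
\end{enumerate}
\end{lem}

\begin{proof}
If $\varphi_i$ occurs in the reduction of $\chi\in\E(t,E)$, then $\langle\Psi_i,\chi\rangle>0$. So $u_i\in\overline{\OO(t,E)}$ by (W1). Together with the hypothesis on $\langle\Psi_i,\chi_j\rangle$, this shows that the $\varphi_i$ are distinct. Hence they exhaust $\IBr(\tilde U)$, and (T) follows.
\end{proof}

If the $\Psi_i$ for a geometric class are its characters $\Gamma_u$, then all members of $\tilde U$ attached to the same $u$ have the same leading term. We denote it by $\varphi_u$.

\subsection{The prime $2$ in types $B$, $C$, $D$ and $E_7$}

\begin{prop}\label{two}
Let $G$ be of type $B$, $C$, $D$ or $E_7$, and let $u\in G^F$ be unipotent with $A(u)$ abelian. In type $E_7$, exclude the classes $2A_2+A_1$ and $A_5+A_1$. Then some $\chi\in\E_2(\Gad^F,1)$ is attached to $u$ and has $\kappa(\chi)=m(u)$.
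\end{prop}

\begin{proof}
Let $\OO$ be the geometric class of $u$.

\emph{Step 1. There is an $F$-stable maximal pair $(t,E)$ for $\OO$, with $t$ a $2$-element, whose class is stable under a subgroup $\Omega'\leq\Omega^F$ of order $|Z_G(u)^F|$.}

Use (W2) if $Z_G(u)^F=1$, and (W3) otherwise. In classical types $t$ is then a $2$-element. We must check that the pair from (W3) is $F$-stable in $G^\vee$, and not only in $G^*$. This is clear if $\Omega'=\Omega$, which leaves type $D_n$ without triality.

Let $z_1$ generate the kernel of $G^\vee\to\mathrm{SO}_{2n}$. The image $\bar t$ of $t$ satisfies $\bar t^4=1$ by \cite{Bon}. Suppose first that $z_1\in\Omega'$. Then $1$ and $-1$ are eigenvalues of $\bar t$, and $E$ is stable under a reflection in either eigenspace. So the $\mathrm{SO}_{2n}$-class of $(\bar t,E)$ is an $\mathrm O_{2n}$-class. It is $F$-stable because $\bar t^q=\bar t^{\pm1}$. The two lifts are conjugate, so the class of $(t,E)$ is $F$-stable as well.

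If $z_1\notin\Omega'$, then $\Omega^F$ contains a second involution. So $n$ is even, $F$ is split and $-1\in W$. Since $\bar t$ is conjugate to $-\bar t$, each primitive fourth root of unity is an eigenvalue of even multiplicity. Thus $t^4=1$ and $t^q=t^{\pm1}$, and again the class is $F$-stable.

In type $E_7$, the element $t$ might fail to be a $2$-element. Then $W(t)$ has type $A_5A_2$ (from (W2)) or $3A_2$ (from (W3)). Hence $A(u)=1$, and $E$ is the truncated induction of the sign character of $W_J$, for a subset $J$ of the affine diagram. The subsets of types $A_5A_2$ and $3A_2$ give the two excluded classes. Any other $J$ omits a node of mark $3$ and a node of mark $1$, $2$ or $4$.

In the first case $W_J$ is therefore conjugate to a parabolic subgroup of $W$, and we replace $t$ by $1$. In the second case $J$ can be chosen $\Omega$-stable. We replace $t$ by the barycentre of an omitted $\Omega$-orbit of vertices of mark $1$, $2$ or $4$. Its image in $G^*$ has order dividing $4$ and $-1\in W$, so the new pair is $F$-stable.

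\emph{Step 2. The action of $\Omega'$ on $\E(t,E)$.}

The group $\Omega'$ acts on $\E(t,E)$ through its permutation action on the factors of $C_{G^\vee}(t)$ that are not of type $A$. There are at most two such factors, so $\Omega'$ fixes some $\chi_0\in\E(t,E)$.

Let $\Omega_1$ be the kernel of the natural representation of $G^\vee$ in classical types, and let $\Omega_1=\Omega$ in type $E_7$. Then $\Omega'\cap\Omega_1$ interchanges no such factors, so it fixes all of $\E(t,E)$. Together with Lemma \ref{attached} and (W0), this settles types $C$ and $E_7$, where $\Omega_1=\Omega$.

\emph{Step 3. Spin groups.}

For $v\in\OO^F$, let $\Omega(v)$ be the group of $z\in\Omega^F$ with $\hat z$ trivial on $C_{\Gad^F}(v)$. It has order $m(v)$. Regard $z\in\Omega^F$ as an $F$-stable character of $Z(G)$. Decompose the functions on the $G^F$-classes in $\OO^F$ under the action of $\Gad^F$. This shows that the number of $\Gad^F$-classes of elements $v$ with $z\in\Omega(v)$ is the number of $F$-stable irreducible characters of $A_G(u)$ above $z$.

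In particular, every $\Omega(v)$ lies in $\Irr(Z_G(u))^F$, which has order $|\Omega'|$. Let $\chi_0$ be attached to $u_0$. By (W0) we have $\Omega'\leq\Omega(u_0)$, so $\Omega(u_0)=\Omega'=\Irr(Z_G(u))^F$.

If $z\notin\Omega_1$, then $z$ is non-trivial on the kernel of $G\to\mathrm{SO}$. By \cite[\S14]{Lu84b}, at most one irreducible character of $A_G(u)$ lies above such a $z$. Hence $\Omega(v)\leq\Omega'\cap\Omega_1$ for all $v$ not conjugate to $u_0$. So $\chi_0$ serves for $u_0$, and any attached member of $\E(t,E)$ serves for the other classes.
\end{proof}

\begin{cor}\label{classical}
Let $G$ be of type $B$, $C$ or $D$ and $\ell=2$. Then $\E_2(G^F,1)$ has a universal basic set.
\end{cor}

\begin{proof}
By \cite[Proposition 2.4]{Ge94}, and \cite{Him} for ${}^3\!D_4$, the number $|\IBr(\tilde U)|$ is the number of unipotent classes of $\Gad^F$. Apply Lemma \ref{triples} with the characters $\Gamma_u$ and those of Proposition \ref{two}. By (W0), the hypotheses of Lemma \ref{criterion} hold.
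\end{proof}

\subsection{Unipotent blocks of $E_6$ and $E_7$}

\begin{prop}\label{E67}
Let $(G,\ell)$ be $(E_6,3)$ or $(E_7,2)$.
\begin{enumerate}
\item Property \textup{(T)} holds.
\item Suppose that $p>5$ and $|Z(G^F)|=\ell$. Then the character $\chi$ in \textup{(T)} can be chosen split whenever $\varphi$ is split.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $|\IBr(\tilde U)|=28$ and $64$ respectively, by \cite[6.6]{GH97}. This also follows from Lemma \ref{relations} below, whose proof does not use this section.

Consider first the classes with $A(u)\neq1$ in $E_6$, and those with $A(u)=\mathfrak S_3$ in $E_7$. They are special, and $A=A(u)$ is Lusztig's canonical quotient. For $a\in A$, a lift of $C_A(a)$ acts on the representation from which $\Gamma_{u_a}$ is induced. Tensoring with $\sigma\in\Irr(C_A(a))$ and inducing gives the Kawanaka character $K_{a,\sigma}$, and $\Gamma_{u_a}=\sum_\sigma\sigma(1)K_{a,\sigma}$. By \cite[Theorem B]{BDT}, the unipotent characters in the corresponding set $\E(1,E)$ can be labelled $\rho_{a,\sigma}$ so that they are dual to the $K_{a,\sigma}$.

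The groups $C_A(a)$ are solvable, so their irreducible Brauer characters lift. For each one, take a lift $\sigma$ and the projective indecomposable character $\Phi$. Use the triple $(u_a,K_{a,\Phi},\rho_{a,\sigma})$. This device is also used in \cite{Roth}.

In $E_6$ this gives $4+4+5$ triples. The $14$ other special classes give one each, with $\Psi=\Gamma_u$ and $\chi$ unipotent. One more comes from the class $2A_2+A_1=\OO(t,\sgn)$, where $t$ has order $3$ and type $3A_2$. The total is $28$.

In $E_7$ we obtain $6+6$ triples. There are $11$ classes with $|A(u)|=2$ and $32$ with $A(u)=1$. So Proposition \ref{two} gives $22+30$ further triples, and the total is $64$. Now apply Lemma \ref{triples}.

(b) Choose $\epsilon=\pm1$ with $3\mid q-\epsilon$ in type $E_6$, and with $4\mid q-\epsilon$ in type $E_7$. Let $L\leq\Gad$ be a Levi subgroup of rational type $(q-\epsilon)^2.D_4(q)$, respectively $(q-\epsilon).E_6^\epsilon(q)$. Its dual is the centraliser of an $\ell$-element $t_0\in G^{\vee F}$ with $\Omega$-stable class, namely the barycentre of the special vertices of the alcove. If $\lambda$ is a unipotent character of $L^F$ in an $\Omega$-stable family, then $\pm R_L^{\Gad}(\hat t_0\lambda)$ is irreducible and split.

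Let $\lambda$ run through the $4$-element family of $D_4$, respectively the $8$-element family of $E_6$. Then $R_L^{\Gad}(\lambda)$ is $\pm\rho$ plus terms of smaller level. Here $\rho$ runs through the unipotent characters belonging to the class $E_6(a_3)$, respectively $E_7(a_5)$. For $\epsilon=1$ this is truncated induction of families \cite[Chapters 4 and 8]{Lu84a}. For $\epsilon=-1$ it follows by Ennola duality \cite[Theorem 3.3]{BMM}. This proves (b) for these two classes.

In type $E_6$, each $\varphi_i$ satisfies $\langle\Gamma_{u_i},\varphi_i\rangle=1$. By (W0) it can split only if $Z_G(u_i)\neq1$. The remaining such classes in our list are $E_6$, $E_6(a_1)$, $2A_2$ and $2A_2+A_1$, all with $A(u)=1$. The first three equal $\OO(t_0,E)$ for the triality-stable special characters $E$ with $a(E)=0$, $1$ and $12$. For the last one, the character chosen in (a) is already split.

In type $E_7$, Proposition \ref{two} and (W0) cover the classes with $A(u)$ abelian. This leaves $D_4(a_1)$, where $Z_G(u)=1$. By (W0), only the Brauer character $\varphi$ with $a=1$ and $\sigma(1)=2$ could split.

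This class is even, so $\Gamma_u$ is induced from a linear character $\xi$. The $\xi$-eigenspace $S$ of the simple module affording $\varphi$ has dimension $2$. The reductive centraliser $C^F$ of $u$ in $\Gad^F$ acts on $S$, and already $\mathfrak S_3$ acts irreducibly. Here $C^\circ$ has type $3A_1$. As $p>5$, the unipotent elements of $C^{\circ F}$ act trivially on $S$. They generate a subgroup of $2$-power index, so by irreducibility all of $C^{\circ F}$ acts trivially.

Since $Z_G(u)=1$, Lang's theorem gives an element of $C^{\circ F}$ outside the image of $G^F$. If $\varphi$ were split, this element would interchange two complementary lines in $S$. So $\varphi$ is not split.
\end{proof}

\begin{lem}\label{graph}
Let $(G,\ell,r)$ be $(D_4,2,3)$ or $(E_6,3,2)$. Let $\gamma$ be an automorphism of $G$ that commutes with $F$ and acts with order $r$ on the diagram. Then each $\gamma$-stable $\varphi\in\IBr(\tilde U)$ is the leading term of a $\gamma$-stable $\chi\in\tilde U$.
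\end{lem}

\begin{proof}
In type $E_6$, all the characters chosen in the proof of Proposition \ref{E67}(a) are $\gamma$-stable. In type $D_4$, if $\varphi_u$ is stable, then so is the geometric class of $u$. There are six such classes. Five come from maximal pairs $(1,E)$. The class with Jordan type $(3,2,2,1)$ comes from $(t,\sgn)$ with $t$ of type $4A_1$. In all six cases $\gamma$ fixes every member of $\E(t,E)$, so Lemma \ref{attached} applies.
\end{proof}

\section{Exceptional groups at bad primes}

The characteristic $p$ is now arbitrary.

\subsection{The relations}

For a connected reductive group $L$, let $V(L)$ be the complex span of the unipotent characters of $L^F$. Let $\Cus(L)$ be its subspace of absolutely cuspidal functions. We identify these spaces for $L$, $L^*$ and $L_{\mathrm{ad}}$. By adjunction, $V(L)$ is spanned by the spaces $R_M^L\Cus(M)$, where $M$ runs over the $F$-stable Levi subgroups.

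Lusztig induction of unipotent characters is independent of $q$ \cite[Theorem 1.33]{BMM}. The next statement combines this with three results valid in all characteristics: the classification of cuspidal character sheaves \cite{LuCS,Sho}, their cleanness \cite{Lu12}, and Shoji's identification of their characteristic functions with almost characters \cite{Sho}.

\begin{thm}[Lusztig, Shoji]\label{cusp}
The space $\Cus(L)$ is zero if $L$ has a factor of type $A_n$, $B_3$, $B_4$, $C_3$, $C_4$, or $D_n$ with $5\leq n\leq8$.

Let $L$ be simple adjoint of type $B_2$, $D_4$ or of exceptional type. Then $\Cus(L)$ has a basis of almost characters whose labels do not depend on $q$. Each is supported on a single geometric conjugacy class. That class is $\ell$-singular exactly in the following cases:
\begin{enumerate}
\item $\ell=2$ in types $B_2$, $D_4$ and $E_7$;
\item $\ell=3$ in type $E_6$;
\item $\ell$ divides the order of $g$, for the label $(g,\sigma)$ in types $G_2$, $F_4$ and $E_8$.
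\end{enumerate}
\end{thm}

In types $F_4$ and $E_8$, the labels $(1,\sgn)$ and $(g_2',\varepsilon)$ have the same Frobenius eigenvalue. We use (c) only up to a possible interchange of these two labels.

Let $K$ have connected centre, with $K/Z(K)$ simple of exceptional type. For semisimple $x\in K^{*F}$ put $C(x)=C_{K^*}(x)$. A Levi subgroup $M$ of $C(x)$ with $\Cus(M)\neq0$ has no factor of type $A$. Inspection of the affine diagrams shows that $M$ is then a Levi subgroup $L^*$ of $K^*$, and $x\in Z(L^*)$. We write $V(C(x))_Y$ for the span of the $R_{L^*}^{C(x)}\Cus(L)$ with $L$ of type $Y$. By \eqref{scal}, these subspaces are mutually orthogonal.

\begin{lem}\label{relations}
\begin{enumerate}
\item The rule $I_x(R_{L^*}^{C(x)}f)=R_L^K(\hat xf)$, for $f\in\Cus(L)$, defines a bijective isometry $I_x\colon V(C(x))\to\mathbb C\E(K^F,x)$.
\item Let $s$ be an $\ell'$-element and $t\in C(s)^F$ an $\ell$-element. Define $\pi_t\colon V(C(st))\to V(C(s))$ by $R_{L^*}^{C(st)}f\mapsto R_{L^*}^{C(s)}f$. Then $(I_{st}h)^\circ=(I_s\pi_th)^\circ$ for all $h$.
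\item The kernel $\KK_s$ of $h\mapsto(I_sh)^\circ$ is spanned by the $R_{L^*}^{C(s)}f$, where $f\in\Cus(L)$ vanishes on the $\ell$-regular elements of $L_{\mathrm{ad}}^F$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply \eqref{scal} to $\hat xf$ and $\hat xf'$. Under duality, only the elements centralising $x$ contribute, and their contributions give formula \eqref{scal} for $C(x)$. So $I_x$ is well defined and isometric. It is onto because Jordan decomposition shows that the dimensions agree. By \eqref{scal}, the only relations among the $R_{L^*}^{C(st)}f$ come from linearity and conjugation, so $\pi_t$ is well defined too. Part (b) holds because $\hat t^{\,\circ}=1$.

For (c), write $h=\sum_iR_{L_i^*}^{C(s)}f_i$. We may take the $L_i^*$ pairwise non-conjugate in $C(s)^F$, and each $f_i$ invariant under $N_{C(s)}(L_i^*)^F$. Distinct sets $\E_\ell(L^F,s')$ are orthogonal for $\langle\ ,\ \rangle^\circ$. So the same computation gives
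\[\langle I_sh,I_sh\rangle^\circ=\sum_i|N_{C(s)}(L_i^*)^F:L_i^{*F}|\,\langle f_i,f_i\rangle^\circ.\]
Finally, $Z(L_i)$ is connected, so $L_i^F$ maps onto $(L_i)_{\mathrm{ad}}^F$.
\end{proof}

\begin{center}\textsc{Proof of Theorem \ref{B}}\end{center}

By Theorem \ref{cusp} and Lemma \ref{relations}, we have $\KK_{\tilde s}=0$ for every $\ell'$-lift $\tilde s\in\tG^{*F}$ of $s$. By Lemma \ref{gen}, the union $\tilde X$ of the series $\E(\tG^F,\tilde s)$ is then a basic set for the blocks $\tilde U$ covering $U=\E_\ell(G^F,s)$.

The group $\Irr(\tG^F/G^F)_{\ell'}$ therefore has the same permutation character on $\tilde X$ and on $\IBr(\tilde U)$. In both sets the stabiliser of $\chi$ has order $\kappa(\chi)$, which is $1$ or $|Z(G^F)|$. So the two sets have the same number of orbits of each kind. Hence $|\E(G^F,s)|=|\IBr(U)|$, and the generating set $\E(G^F,s)$ is a basic set. By Lemma \ref{gen} it is universal. \qed

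\medskip

Now let $K$ be simple adjoint. Let $J_x$ be the Jordan decomposition, and let $\varepsilon_K$ be $-1$ raised to the $\F_q$-rank of $K$. Then $\eta_x=\varepsilon_K\varepsilon_{C(x)}J_xI_x$ is an isometry of $V(C(x))$.

Unipotent characters of $E_7(q)$ are determined by their uniform projections, apart from four pairs $\{\lambda,\bar\lambda\}$ \cite[\S4.5]{GM}. Two of these pairs form the exceptional family, and their differences span $\Cus(E_7)$. The other two, the \emph{$\theta$-pairs}, lie in the Harish-Chandra series of $E_6[\theta]$ and $E_6[\theta^2]$. For all other $\lambda$ put $\bar\lambda=\lambda$.

\begin{lem}\label{eta}
The map $\eta_x$ is the identity unless $K=E_8$ and $C(x)$ has type $E_6A_2$ or $E_7A_1$. In these cases it stabilises $V(C(x))_{E_6}$ and $V(C(x))_{E_7}$, and it is the identity on their orthogonal complement. In type $E_7A_1$ it also fixes every $(\lambda+\bar\lambda)\otimes\mu$.
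\end{lem}

\begin{proof}
By \cite[Theorem 4.7.5]{GM} and Lemma \ref{Mackey}, Jordan decomposition commutes with $R_L^K$ up to the usual sign. The only possible exceptions are the two named centralisers, with $L$ having a factor of type $E$. This proves everything except in type $E_7A_1$.

In that case, apply $I_x$ to the characters induced from the two Levi subgroups of type $E_7$. We find that $\eta_x(\lambda\otimes(1\pm\mathrm{St}))$ is a virtual character of norm $2$, with the same uniform projection as $\lambda\otimes(1\pm\mathrm{St})$. So it equals $\lambda'\otimes1\pm\lambda''\otimes\mathrm{St}$ with $\lambda',\lambda''\in\{\lambda,\bar\lambda\}$. By orthogonality, $\bar\lambda$ leads to $\bar\lambda'$ and $\bar\lambda''$. Hence $\eta_x$ fixes the sums and stabilises each space $(\lambda-\bar\lambda)\otimes V(A_1)$. The remaining claims follow.
\end{proof}

\subsection{Unipotent blocks in arbitrary characteristic}

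By Dirichlet's theorem we can choose a prime $q'>5$ congruent to $q$ modulo a large power of $\ell$. A prime on a symbol refers to the group over $\F_{q'}$ with the same complete root datum.

The Sylow $\ell$-subgroups of corresponding maximal tori agree, as subgroups of $Y\otimes\mathbb Q_\ell/\Z_\ell$ for the cocharacter lattice $Y$. So the classes of rational $\ell$-elements of the dual groups correspond, and corresponding centralisers have the same type. Jordan decomposition then gives a bijection
\[\tilde U=\E_\ell(\Gad^F,1)\longrightarrow\tilde U',\qquad\chi\mapsto\chi',\]
which preserves $\kappa$.

\begin{prop}\label{transfer}
Let $G$ be of exceptional type. Match the members of each $\theta$-pair suitably. Then $\chi^\circ\mapsto\chi'^\circ$ extends to an isomorphism $\Lambda(\tilde U)\to\Lambda(\tilde U')$.
\end{prop}

\begin{proof}
Take $K=\Gad$ and $s=1$. By Lemma \ref{relations}, we have $\mathbb C\otimes\Lambda(\tilde U)=V(K)/\KK_1$. By Theorem \ref{cusp}, $\KK_1=\KK_1'$, provided that the two labels mentioned after that theorem are not interchanged between $q$ and $q'$. This matters only for $\ell=2$.

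Let $P$ be the operator on $V(K)$ representing $\langle\ ,\ \rangle^\circ$. Its matrix has entries in $\Z[1/2]$. If $f$ is one of the basis elements of $\Cus(L)$, then $P$ acts on $R_L^Kf$ by $0$ or by $|Z(L)^F|_2^{-1}$, according to the support of $f$. An interchange would make $P-P'$ the difference of the projections onto the two almost characters. Its diagonal entry at the special character of the family would be $\pm(8^{-2}-24^{-2})$ in type $F_4$, and $\pm(8^{-2}-120^{-2})$ in type $E_8$. Neither lies in $\Z[1/2]$.

Now let $\chi\in\E(K^F,t)$. Its reduction is the class of $\varepsilon_K\varepsilon_{C(t)}\pi_t\eta_t^{-1}J_t(\chi)$. This does not depend on $q$ when $\eta_t=1$. If $\ell=3$ and $C(t)$ has type $E_6A_2$, then $\pi_t$ maps $V(C(t))_{E_6}$ into $\KK_1$. So $\eta_t$ has no effect, by Lemma \ref{eta}.

If $\ell=2$ and $C(t)$ has type $E_7A_1$, then $\pi_t$ maps $V(C(t))_{E_7}$ into $\KK_1$. Lemma \ref{eta} then determines all reductions, except that for $\chi_1$, $\chi_2$ coming from a $\theta$-pair it determines only $\chi_1^\circ+\chi_2^\circ$.

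By \cite{Eng}, the distribution of the unipotent characters of $E_8(q)$ into $2$-blocks depends only on $q$ modulo $4$. Moreover, no $2$-block meets the Harish-Chandra series of both $E_6[\theta]$ and $E_6[\theta^2]$. The characters $\chi_1$ and $\chi_2$ lie in the Harish-Chandra series of $\hat tE_6[\theta]$ and $\hat tE_6[\theta^2]$. So they lie in different blocks. Their reductions are therefore the two block components of their sum, and these are the same for $q$ and $q'$.
\end{proof}

\begin{prop}\label{unip}
Let $G$ be simple of exceptional type and let $\ell$ be bad. Then $\E_\ell(G^F,1)$ has a universal basic set.
\end{prop}

\begin{proof}
Roth \cite{Roth} proved that, in good characteristic and for bad $\ell$, the unipotent blocks of a simple adjoint exceptional group have a unitriangular decomposition matrix. So $\tilde U'$ has a basic set. By Proposition \ref{transfer}, so does $\tilde U$.

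Suppose that $\ell\nmid|Z(G^F)|$. Then each $\hat z$ with $1\neq z\in\Omega^F$ moves $\tilde U$ to a disjoint union of blocks. Hence restriction identifies the ordinary and Brauer characters of $\tilde U$ with those of $\E_\ell(G^F,1)$. All extensions to $\tG^F$ are linear twists of members of $\tilde U$. So the restricted basic set is universal.

There remain $(E_6,3)$ and $(E_7,2)$ with $|Z(G^F)|=\ell$. We use the following theorem of Eteve \cite[\S1.2]{Ete}. \emph{For a group with connected centre and $q'$ sufficiently close to $q$ in $\Z_\ell$, the categories of unipotent representations over $\F_\ell$ for $q$ and $q'$ are equivalent, by an equivalence preserving the Deligne--Lusztig cohomology complexes.}

Identify $\Lambda=\Lambda(\tilde U)=\Lambda(\tilde U')$ by Proposition \ref{transfer}. This lattice has the two bases $\mathcal B=\IBr(\tilde U)$ and $\mathcal B'=\IBr(\tilde U')$. After extension of scalars, Eteve's equivalence gives an automorphism $\gamma$ of $\Lambda$ with $\gamma\mathcal B'=\mathcal B$. It fixes the reductions of all uniform functions. We use positivity to compare the two bases.

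Let $\mathcal B'_d$ be the set of elements of $\mathcal B'$ of level at most $d$, and put $\Lambda_d=\Z\mathcal B'_d$. By (T), $\Lambda_d$ is also spanned by the $\chi^\circ$ with $\chi'$ of level at most $d$. Put $v_d=\sum\chi'(1)\chi^\circ$, summed over these $\chi$. Its support in $\mathcal B'$ is exactly $\mathcal B'_d$.

The projection of the regular character to a family is uniform, so $\gamma v_d=v_d$. Thus the support of $v_d$ in $\mathcal B$ is $\gamma\mathcal B'_d$. Each $\chi^\circ$ is a non-negative combination of $\mathcal B$, so $\Lambda_d\subseteq\gamma\Lambda_d$. Both are direct summands of $\Lambda$ of the same rank, so they are equal.

In $\Lambda_d/\Lambda_{d-1}$ write $\varphi'_i=\sum_jm_{ij}\gamma\varphi'_j$. The $m_{ij}$ are non-negative integers, because each $\varphi_i'$ is the image of some $\chi^\circ$. We also have $v_d=\sum_ic_i\varphi'_i=\sum_ic_i\gamma\varphi'_i$ there, with all $c_i>0$. Adding coefficients gives
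\[\sum_ic_i\Bigl(\sum_jm_{ij}-1\Bigr)=0.\]
So the invertible matrix $(m_{ij})$ is a permutation matrix. We obtain a bijection $\varphi'\mapsto\varphi$ from $\mathcal B'$ to $\mathcal B$. Transport levels along it. Then $\chi$ has leading term $\varphi$ whenever $\chi'$ has leading term $\varphi'$.

If $\varphi'$ is split, Proposition \ref{E67}(b) gives a split $\chi$ with leading term $\varphi$. Then $\varphi$ is split, by Lemma \ref{indexl}(a). The same lemma shows that $\mathcal B$ and $\mathcal B'$ have equally many split members. So every split $\varphi$ arises in this way, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{The remaining quasi-isolated blocks}

We use the classification of quasi-isolated elements in \cite{Bon}, reproduced in \cite[Table 1]{Hol}. It shows that Theorem \ref{B} covers all quasi-isolated $\ell'$-elements $s\neq1$, apart from those in the following table.

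\begin{center}
\begin{tabular}{|c|c|c|l|l|}\hline
No.&$G$&$\ell$&$C^\circ_{G^*}(s)$&obstruction\\\hline\hline
1&$E_6$&2&$D_4$&$\ell$ bad for $C^\circ_{G^*}(s)$\\
2&$E_7$&3&$E_6$&$\ell$ bad for $C^\circ_{G^*}(s)$\\\hline
3&$E_8$&2&$E_6A_2$&$\ell$ bad for $C^\circ_{G^*}(s)$\\
4&$E_8$&3&$E_7A_1$&$\ell$ bad for $C^\circ_{G^*}(s)$\\\hline
5&$E_6$&3&$A_5A_1$&$|Z(G^F)|=\ell$\\
6&$E_7$&2&$A_5A_2$&$|Z(G^F)|=\ell$\\\hline
\end{tabular}
\end{center}

\begin{prop}\label{rest}
In each of these cases $U=\E_\ell(G^F,s)$ has a universal basic set.
\end{prop}

\begin{proof}
\emph{Cases 1 and 2.} Here $p>3$, and $C_{\tG^*}(\tilde s)$ is a Levi subgroup $\tilde L^*$. By \cite{BR}, the map $\lambda\mapsto\pm R_{\tilde L}^{\tG}(\hat{\tilde s}\lambda)$ identifies the decomposition matrices of $\E_\ell(\tilde L^F,1)$ and $\E_\ell(\tG^F,\tilde s)$. Transport levels from $L_{\mathrm{ad}}^F$.

A Brauer character has $\kappa>1$ only if it is fixed by $\hat z$ for some $z\in\Omega^F$ of order $r=|Z(G^F)|>1$. In that case, multiplication by $\hat z$ corresponds to conjugation by an element of $N_{G^F}(\tilde L)$ acting with order $r$ on the diagram. So Lemma \ref{graph} supplies the characters required in Lemma \ref{criterion}.

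\emph{Cases 3 and 4.} The centre is trivial, so any basic set will do. Write $C(s)=C_1C_2$ with $C_2$ of type $A$. The centres of $C_1$ and $C_2$ and of their simply connected covers are $\ell'$-groups. So the members of $U$ have labels $(t_1,\lambda_1;t_2,\lambda_2)$, where $t_i\in C_i^F$ is an $\ell$-element and $\lambda_i$ is a unipotent character of its centraliser.

The pairs $(t_1,\lambda_1)$ also label the characters in the unipotent blocks $U_1$ of the adjoint group of type $C_1$. By the first paragraph of the proof of Proposition \ref{unip}, $U_1$ has a basic set $X_1$.

The kernel $\KK_s$ is $V(C(s))_{D_4}$ in Case 3 and $V(C(s))_{E_6}$ in Case 4. It is stable under $\eta_s$, and it is the tensor product of $V(C_2)$ with the kernel for $U_1$. Hence $J_s$ identifies
\[\mathbb C\otimes\Lambda(U)=\Lambda(U_1)\otimes V(C_2).\]

Let $t=t_1t_2$ with $t_1\neq1$. Then $\eta_{st}=1$. Modulo $\KK_s$, the image of $\pi_t$ involves only tori and Levi subgroups of type $D_4$, on which $\eta_s$ is the identity. By Lemma \ref{relations}(b), the character labelled $(t_1,\lambda_1;t_2,\lambda_2)$ therefore reduces to
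\[\pm\chi^\circ_{t_1,\lambda_1}\otimes R^{C_2}_{C_{C_2}(t_2)}(\lambda_2).\]
For $t=1$ the same formula holds by definition. If $t_1=1\neq t_2$, then $C(st)$ is a Levi subgroup of $G^*$, and the reduction is an integral combination of reductions of members of $\E(G^F,s)$.

Thus $\Lambda(U)=\Lambda(U_1)\otimes\Z\E(C_2^F,1)$. The characters with $(t_1,\lambda_1)\in X_1$ and $t_2=1$ form a basic set.

\emph{Cases 5 and 6.} Again $p>3$. Put $k=6/\ell\in\{2,3\}$, and note that $k$ has exactly $k$ partitions. Lift $s$ to an element of order $k$ in $G^{\vee F}$. Its centraliser $C$ is the quotient of $\mathrm{SL}_6\times\mathrm{SL}_k$ by a central subgroup of order $k$, and $\Omega=Z(\mathrm{SL}_6)_\ell$.

By Lemmas \ref{relations} and \ref{eta}, the reductions of $\E(\Gad^F,s)$ are independent. In terms of them, the character labelled $(st,\lambda)$ reduces to $\pm R_{C(st)}^C(\lambda)$. So $\tilde U=\E_\ell(\Gad^F,s)$ has the same relations as the unipotent blocks of $\mathrm{PGL}_6(\epsilon q)\times\mathrm{PGL}_k(\epsilon q)$, for the appropriate sign $\epsilon$. The action of $\Omega$ on ordinary characters is also the same.

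Now use the proof of Proposition \ref{typeA} and Lemma \ref{indexl}(a). They show that $\IBr(\tilde U)$ has $k^2$ split members, and that $\tilde U$ has a basic set $\tilde X$ with $k^2$ split members. The latter are precisely the split characters in $\E(\Gad^F,st_0)$, where $t_0\in\mathrm{SL}_6$ is semisimple with characteristic polynomial $(X^\ell+(-1)^\ell)^k$.

Let $X$ consist of the constituents of the restrictions of $\tilde X$. By Lemma \ref{indexl}(b), it remains to show that $X$ generates $\Lambda(U)$ over $\Z[1/\ell]$. On $\tG^F$-invariants this holds because $\tilde X$ is a basic set.

Let $x\in G^*$ be the image of $st_0$. The complement of the invariants in $\mathbb CX$ is the non-invariant part $V^-$ of $\mathbb C\E(G^F,x)$, of dimension $(\ell-1)k^2$. We claim that $V^-$ has a basis that is orthogonal for both scalar products and on which their ratios are powers of $\ell$. Granting this, $\langle\ ,\ \rangle^\circ$ is unimodular on $V^-\cap\Z[1/\ell]X$. The form is $\Z[1/\ell]$-valued on $\Lambda(U)$, so this sublattice has index $1$ in the non-invariant part of $\Z[1/\ell]\Lambda(U)$, as required.

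To prove the claim, consider the Levi subgroup of $C$ of type $kA_{\ell-1}$ whose roots lie in $\mathrm{SL}_6$. Its relative Weyl group is $\mathfrak S_k\times\mathfrak S_k$, so it has $k^2$ classes of rational forms in $C$. Each form contains a rational conjugate of $t_0$ whose $k$ blocks have characteristic polynomial $X^\ell+(-1)^\ell$. This element is regular in the Levi subgroup. Its class there is stable under $\Omega$ and under the normaliser in $C$.

These subgroups are also Levi subgroups of $G^\vee$. Their duals $L\leq G$ have type $2A_2$, respectively $(3A_1)''$, and they are minimal among the Levi subgroups with disconnected centre. Each $\E(L^F,x)$ consists of $\ell$ semisimple characters, permuted cyclically by the diagonal automorphisms. Let $f=f_{L,\zeta}$ be an eigenvector in their span, for a non-trivial character $\zeta$ of the diagonal group.

Proper Levi subgroups of $L$ have connected centre, so $f$ is absolutely cuspidal. Non-central semisimple elements of $L$ have proper Levi subgroups as their centralisers. By the character formula for Lusztig restriction, $f$ is therefore supported on elements with central semisimple part. As $Z(L)^F$ acts on $f$ by a character,
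\[\langle f,f\rangle^\circ=|Z(L)^F|_\ell^{-1}\langle f,f\rangle.\]

An element $n\in N_{G^F}(L)$ stabilising $\E_\ell(L^F,s)$ stabilises $\E(L^F,x)$, so it multiplies $f$ by a scalar. The Alvis--Curtis dual of a Gelfand--Graev character of $L^F$ is supported on regular unipotent elements, and it contains exactly one member of $\E(L^F,x)$ \cite[Chapter 14]{DM}. So $f(u)\neq0$ for some regular unipotent $u\in L^F$. For the classes $2A_2$ and $(3A_1)''$ we have $A_G(u)=Z(G)$. Hence the $\ell$ regular unipotent classes of $L^F$ are not fused in $G^F$. So $n$ fixes the class of $u$, and the scalar is $1$.

By \eqref{scal}, the $(\ell-1)k^2$ functions $R_L^Gf_{L,\zeta}\in V^-$ are now non-zero and orthogonal for both scalar products, with ratios $|Z(L)^F|_\ell^{-1}$. This proves the claim, so $X$ is a basic set.

Condition (U1) is clear. The stabilisers in (U2) are $G^FZ(\tG^F)$ and $\tG^F$. For them, (U2) follows by linear twisting from the fact that $X$ and $\tilde X$ are basic sets.
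\end{proof}

\begin{center}\textsc{Proof of Theorem \ref{A}}\end{center}

By Proposition \ref{Clifford}(b), it suffices to find a universal basic set of $\E_\ell(G^F,s)$ for each semisimple, simply connected $G$ and each $s$. By induction on $\dim G$ and Lemma \ref{reduce}, we may assume that $G$ is simple and $s$ is quasi-isolated.

Suppose that $\ell$ is good for $G$ and $\ell\nmid|Z(G^F)|$. Then $\E(G^F,s)$ is a basic set by \cite[Theorem A]{Ge93}, and it is universal by Lemma \ref{gen}. In the other cases we argue by type.

In type $A$, use Proposition \ref{typeA}. In types $B$, $C$ and $D$ we have $\ell=2$. Quasi-isolated elements of these types have $2$-power order, so $s=1$ and Corollary \ref{classical} applies. In exceptional types $\ell$ is bad. Use Proposition \ref{unip} if $s=1$. If $s\neq1$, use Theorem \ref{B} with Lemma \ref{gen}, or Proposition \ref{rest}. \qed

\begin{center}\textsc{Proof of Corollary \ref{C}}\end{center}

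The group $Z_\ell$ acts trivially on all simple modules in characteristic $\ell$. So the set given by Theorem \ref{A} is a basic set of $G^F/Z_\ell$. The blocks of $G^F/Z$ are the blocks of this group on which $Z_{\ell'}$ acts trivially. \qed

\end{document}
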